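\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{main}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\begin{center}
{\large\bf The Reverse $L_p$ Petty Projection Inequality}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}
\footnotesize {\bf Abstract.} For every $1<p<\infty$, parallelotopes are shown to be the only origin-symmetric convex bodies of given volume whose polar $L_p$ projection bodies have minimal volume. For $1\le p\le 2$, a companion inequality for asymmetric bodies is obtained, with simplices as extremals. Both results rest on a Pr\'ekopa type theorem for subspaces of $L_p$, which takes the place of the Brascamp--Lieb inequality.
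\end{quote}

\section{Introduction}

Many affine invariants of convex bodies are known to attain one of their extreme values at ellipsoids. Far less is known about the opposite extreme, where simplices or parallelotopes are expected. The most productive approach to these reverse problems is due to Ball \cite{ball89,ball91}, who combined isotropic measures with the Brascamp--Lieb inequality. It was developed by Barthe \cite{barthe} and by Lutwak, Yang, and Zhang \cite{LYZell,LYZ04,LYZ05}. Schuster and Weberndorfer \cite{SW} showed that a number of the resulting simplex inequalities are instances of two volume inequalities for Wulff shapes. Through the isotropic normalization, results of this kind compare a body with an ellipsoid.

A central inequality whose reverse form is not of this kind is the $L_p$ Petty projection inequality of Lutwak, Yang, and Zhang \cite{LYZ00}. It states that, among convex bodies of given volume, origin-symmetric ellipsoids have polar $L_p$ projection bodies of maximal volume. It is the geometric core of the sharp affine $L_p$ Sobolev inequality.

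To our knowledge, a sharp reverse inequality has been found for two exponents only. For $p=2$, the $L_p$ projection body is an ellipsoid and Ball's method applies, both to origin-symmetric bodies \cite{LYZell} and to bodies with centroid at the origin \cite{SW}. For $p=1$, Zhang \cite{zhang} proved that simplices are the minimizers among all convex bodies. The symmetric case, a conjecture attributed to Makai and Martini, was settled very recently by Li and Huang \cite{LH}. For other exponents, the estimates of \cite{LYZ04,LYZ05} lose a factor exponential in the dimension. The difficulty is that the Brascamp--Lieb inequality bounds the volumes of the body and of its polar $L_p$ projection body from the \emph{same} side.

In this article we solve the problem for origin-symmetric bodies, for all $p>1$ and in all dimensions, including the equality cases.

\medskip

We work in $\R^n$, $n\ge2$. Convex bodies contain the origin in their interiors. We write $V$ for volume, and $K^*$, $h(K,\cdot)$ and $S(K,\cdot)$ for the polar body, the support function and the surface area measure of $K$. The $L_p$ surface area measure is $dS_p(K,\cdot)=h(K,\cdot)^{1-p}dS(K,\cdot)$, and $B_p^n$ is the unit ball of $\ell_p^n$.

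\medskip

\noindent{\bf Definition} \emph{For $1\le p<\infty$, the \emph{$L_p$ projection body} $\Pi_pK$ of a convex body $K$ is defined by}
\[h(\Pi_pK,x)^p=\frac1{V(K)}\int_{S^{n-1}}|x\cdot u|^p\,dS_p(K,u).\]
\emph{Its polar is denoted by $\Pi_p^*K$.}

\medskip

This is a dilate of the body introduced in \cite{LYZ00}. It is normalized so that $\Pi_p^*(\phi K)=\phi\,\Pi_p^*K$ for $\phi\in\mathrm{GL}(n)$ and $\Pi_p^*[-1,1]^n=B_p^n$.

\begin{main}\label{main1}
Suppose $1<p<\infty$ and $K$ is an origin-symmetric convex body in $\R^n$. Then
\[V(\Pi_p^*K)\ge\frac{\Gamma(1+1/p)^n}{\Gamma(1+n/p)}\,V(K),\]
with equality if and only if $K$ is a parallelotope.
\end{main}

For asymmetric bodies we use the embedding $u\mapsto(-u,h(K,u))$ that underlies the simplex inequalities of \cite{SW}. Define $\widehat\Pi_pK\subseteq\R^n\times\R$ by
\[h(\widehat\Pi_pK,(x,r))^p=\frac{n+1}{nV(K)}\int_{S^{n-1}}|r\,h(K,u)-x\cdot u|^p\,dS_p(K,u).\]
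The section of its polar $\widehat\Pi_p^*K$ by the hyperplane $r=0$ is $(\frac n{n+1})^{1/p}\,\Pi_p^*K$.

\begin{main}\label{main2}
Suppose $1\le p\le2$ and $K$ is a convex body in $\R^n$ with centroid at the origin. Then
\[V(\widehat\Pi_p^*K)\ge\frac{n!\,V(B_p^{n+1})}{(n+1)^{n+1}}\,V(K).\]
Equality holds for simplices and, if $p>1$, only for simplices.
\end{main}

For $p=2$ this is the $L_2$ volume ratio inequality of \cite[Corollary 6.2]{SW}. The main tool for both theorems is the following result on marginals.

\begin{main}\label{main3}
Suppose $1\le p<\infty$ and $(\R^n,\|\cdot\|)$ is isometric to a subspace of $L_p$. For $\theta\ne o$, let
\[g(t)=\int_{\{x\,:\,\theta\cdot x=t\}}e^{-\|x\|^p}\,dx.\]
Then $s\mapsto g(s^{1/p})$ is log-concave on $(0,\infty)$ if $p\le2$, and log-convex if $p\ge2$.
\end{main}

For $p=1$ this is a case of Pr\'ekopa's theorem. For a coordinate direction of $\ell_p^n$ the function is log-affine.

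To deduce Theorems \ref{main1} and \ref{main2}, we replace $S_p(K,\cdot)$ by the solution of a minimization problem over measures and let $p$ vary. Theorem \ref{main3} shows that the minimum increases on $[1,2]$ and decreases on $[2,\infty)$. Hence only the endpoints $p=1$ and $p=\infty$ have to be examined, and the second is trivial. The theorem of Li and Huang is needed only for the range $1<p<2$ of Theorem \ref{main1}.

Section 6 contains applications to Wulff shapes, $p$-summing norms and moment inequalities. We also show there that, for $1\le p\le2$, simplices minimize $V(\Pi_p^*K)/V(K)$ among bodies with centroid at the origin up to a factor $n+1$. We do not remove this factor. As $p\to\infty$, the asymmetric problem becomes that of the Kovner--Besicovitch measure of symmetry, for which we prove the lower bound $(16/27)^n$.

\section{Background material}

In this section we fix notation and state the results that we quote. For standard facts on convex bodies, see \cite{schneider}.

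We use the Brunn--Minkowski inequality and Minkowski's first inequality,
\begin{equation}\label{mink}
\frac1{nV(L)}\int_{S^{n-1}}h(K,u)\,dS(L,u)\ge\left(\frac{V(K)}{V(L)}\right)^{1/n}.
\end{equation}
By Minkowski's existence theorem and a dilation, every even measure on $S^{n-1}$ whose support spans $\R^n$ equals $S(L,\cdot)/V(L)$ for some origin-symmetric convex body $L$.

The classical projection body of $L$ is $\frac12V(L)\Pi_1L$. Li and Huang proved that parallelotopes minimize the volume of its polar among symmetric bodies of given volume. In our normalization this reads as follows.

\begin{prop}[\cite{LH}]\label{LH}
If $L$ is an origin-symmetric convex body in $\R^n$, then $n!\,V(\Pi_1^*L)\ge V(L)$.
\end{prop}

Let $\mu$ be a finite Borel measure on $\R^n$ with compact support. We call $\mu$ \emph{spanning} if its support spans $\R^n$. Put
\[N_{p,\mu}(x)=\int|b\cdot x|^p\,d\mu(b),\qquad I_p(\mu)=\frac1{\Gamma(1+1/p)^n}\int_{\R^n}e^{-N_{p,\mu}(x)}\,dx.\]
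Then $I_p(\mu)$ is finite if and only if $\mu$ is spanning. The norms in Theorem \ref{main3} are exactly the functions $N_{p,\mu}^{1/p}$ with $\mu$ spanning. Polar coordinates give
\begin{equation}\label{polar}
I_p(\mu)=\frac{\Gamma(1+n/p)}{\Gamma(1+1/p)^n}\,V(\{N_{p,\mu}\le1\})=\frac{2^n}{V(B_p^n)}\,V(\{N_{p,\mu}\le1\}).
\end{equation}
A spanning measure $\mu$ is a weak limit of finitely supported measures $\mu_j$ on $\supp\mu$, and then $N_{p,\mu_j}/N_{p,\mu}\to1$ uniformly on $\R^n\setminus\{o\}$. This justifies the reductions to finite support made below.

For a convex body $K$, let $\mu_K$ be the image of the measure $h(K,\cdot)\,dS(K,\cdot)/V(K)$ under $u\mapsto u/h(K,u)$. It has total mass $n$, it is supported in $K^*$, and
\begin{equation}\label{muK}
\int b\,d\mu_K(b)=o,\qquad \Pi_p^*K=\{N_{p,\mu_K}\le1\}.
\end{equation}

Given $p$ and a spanning measure $\mu$, we denote by $Y$ a random vector with density proportional to $e^{-N_{p,\mu}}$. We denote by $\zeta$ a real random variable with density proportional to $e^{-|t|^p}$. By homogeneity,
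\begin{equation}\label{energy}
\E\,N_{p,\mu}(Y)=\frac np,\qquad \E|\zeta|^p=\frac1p.
\end{equation}

\section{Marginals of subspaces of $L_p$}

Here we prove Theorem \ref{main3} and derive a moment inequality together with its equality conditions. Throughout, $k=n-1$.

The proof for $p\ge2$ uses the concavity property behind Hanner's inequality \cite{hanner}. We combine it with the passage to sum and difference variables, a device used by Brascamp and Lieb \cite{BL} and by Lieb \cite{lieb}.

Let $\mathcal H_p$ be the class of even continuous functions $F:\R\times\R^k\to\R$ that grow at least linearly and for which
\begin{equation}\label{class}
s\mapsto F(m+s^{1/p}z)+F(m-s^{1/p}z)
\end{equation}
is concave on $(0,\infty)$ for all $m,z\in\R\times\R^k$.

\begin{prop}\label{doubling}
If $F\in\mathcal H_p$, then $G_F(s)=\int_{\R^k}e^{-F(s^{1/p},x)}\,dx$ is log-convex on $(0,\infty)$.
\end{prop}

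\begin{proof}
Call $\alpha\ge0$ \emph{admissible} if $s^{-\alpha}G_F(s)$ is log-convex for every $F\in\mathcal H_p$. Recall that integrals of log-convex functions are log-convex, by H\"older's inequality.

A dilation gives
\[s^{-k/p}G_F(s)=\int_{\R^k}e^{-F(s^{1/p}(1,x))}\,dx.\]
Since $F$ is even, (\ref{class}) with $m=o$ shows that the integrand is log-convex in $s$. So $k/p$ is admissible.

Next, for $F\in\mathcal H_p$ and any $m$, the function $F_m(z)=F(m+z)+F(m-z)$ belongs to $\mathcal H_p$. Indeed, it is even and grows at least linearly, and
\[F_m(m'+z)+F_m(m'-z)=F_{m+m'}(z)+F_{m-m'}(z).\]
Put $t=s^{1/p}$. Using the evenness of $F$ and substituting $x=y+w$, $x'=y-w$, we obtain
\[G_F(s)^2=\int_{\R^k}\int_{\R^k}e^{-F(t,x)-F(-t,x')}\,dx\,dx'=2^k\int_{\R^k}G_{F_{(0,y)}}(s)\,dy.\]
If $\alpha$ is admissible, it follows that $s^{-\alpha}G_F(s)^2$ is log-convex. Thus $\alpha/2$ is admissible. Hence $2^{-j}k/p$ is admissible for every $j$, and we let $j\to\infty$.
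\end{proof}

For $p\le2$ we need a variance bound. For arbitrary convex $F$ it holds with $k$ in place of $k/p$ (see \cite{nguyen,FMW}). We follow the $L^2$ method used for dimensional variance inequalities in \cite{nguyen,BGG}. The factor $p$ is gained from the representation of $e^{-|t|^p}$ as a mixture of Gaussians (cf.\ \cite{ENT}).

\begin{prop}\label{varent}
Suppose $1\le p\le2$ and $\ell_1,\dots,\ell_m$ are affine functions on $\R^k$ whose gradients $b_1,\dots,b_m$ span $\R^k$. Let $F=\sum_j|\ell_j|^p$, and let $X$ have density proportional to $e^{-F}$. Then $\Var F(X)\le k/p$.
\end{prop}

\begin{proof}
By dominated convergence, it suffices to prove the bound for
\[F=\sum_j\varphi(\ell_j),\qquad\varphi(t)=(t^2+\varepsilon)^{p/2},\quad\varepsilon>0.\]
Put $w(t)=p(t^2+\varepsilon)^{p/2-1}$ and $B(x)=\sum_jw(\ell_j(x))\,b_j\otimes b_j$. Then $\varphi'(t)=t\,w(t)$ and $\varphi''\ge(p-1)w$, so that
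\begin{equation}\label{hess}
D^2F\ge(p-1)B.
\end{equation}

The function $r\mapsto e^{-(r+\varepsilon)^{p/2}}$ is completely monotone. Hence there is a finite measure $\sigma$ on $(0,\infty)$, with finite moments, such that $e^{-\varphi(t)}=\int e^{-\tau t^2/2}\,d\sigma(\tau)$. We may therefore realize $X$ as the first component of a pair $(X,\tau)$ with law proportional to
\[\exp\Big(-\frac12\sum_j\tau_j\ell_j(x)^2\Big)\,dx\,d\sigma(\tau_1)\cdots d\sigma(\tau_m).\]
Differentiating the mixture formula with respect to $t^2$ gives $\E[\tau_j\,|\,X]=w(\ell_j(X))$. So the random matrix $M=\sum_j\tau_j\,b_j\otimes b_j$ and the random vector $\xi=\sum_j\tau_j\ell_j(X)\,b_j$ satisfy
\[\E[M\,|\,X]=B(X),\qquad\E[\xi\,|\,X]=\nabla F(X).\]
Given $\tau$, the vector $X$ is Gaussian with covariance $M^{-1}$, and $\xi=M(X-\E[X\,|\,\tau])$. Thus $\E\,\xi\cdot M^{-1}\xi=k$.

Let $u$ be smooth with compact support, and put $\mathcal Lu=\Delta u-\nabla F\cdot\nabla u$. With all functions evaluated at $X$, integration by parts gives
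\[a:=-\E[F\,\mathcal Lu]=\E[\nabla F\cdot\nabla u]=\E\,\Delta u\]
and Bochner's identity
\[\E(\mathcal Lu)^2=\E\operatorname{tr}\big((D^2u)^2\big)+\E[\nabla u\cdot D^2F\,\nabla u].\]
The first term on the right is at least $a^2/k$. For the second term, the Cauchy--Schwarz inequality yields
\[a^2=\big(\E[\xi\cdot\nabla u]\big)^2\le k\,\E[\nabla u\cdot M\nabla u]=k\,\E[\nabla u\cdot B\nabla u].\]
Together with (\ref{hess}), this shows that
\begin{equation}\label{dual}
\big(\E[F\,\mathcal Lu]\big)^2\le\frac kp\,\E(\mathcal Lu)^2.
\end{equation}

The functions $\mathcal Lu$ are dense among the mean zero functions in $L^2(e^{-F}dx)$ (cf.\ \cite{CFM}). Indeed, if $f$ is orthogonal to all of them, then $f$ is smooth and $\mathcal Lf=0$. Hence $\E|\nabla(\chi f)|^2=\E f^2|\nabla\chi|^2$ for every cutoff function $\chi$, which forces $f$ to be constant. Letting $\mathcal Lu\to F-\E F$ in (\ref{dual}) completes the proof.
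\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Write $\|\cdot\|^p=N=N_{p,\mu}$ and choose $v$ with $\theta\cdot v=1$, so that
\begin{equation}\label{gform}
g(s^{1/p})=\int_{\theta^\perp}e^{-N(s^{1/p}v+x)}\,dx=s^{k/p}\int_{\theta^\perp}e^{-sN(v+x)}\,dx.
\end{equation}

Let $p\ge2$. For $c\ge0$, the derivative of $|c+s^{1/p}|^p+|c-s^{1/p}|^p$ with respect to $s$ is
\[(p-1)\int_{r-1}^{r+1}|y|^{p-2}\,dy,\qquad r=c\,s^{-1/p}.\]
This is nondecreasing in $r\ge0$ and therefore nonincreasing in $s$. Consequently each function $z\mapsto|b\cdot z|^p$ satisfies the concavity condition (\ref{class}). Integrating in $b$, we see that $F(t,x)=N(tv+x)$ belongs to $\mathcal H_p$, and Proposition \ref{doubling} applies.

Let $p\le2$. We may assume that $\mu$ has finite support. By (\ref{gform}),
\[s^2\frac{d^2}{ds^2}\log g(s^{1/p})=\Var F(X)-\frac kp,\]
where $F(x)=sN(v+x)$ and $X$ has density proportional to $e^{-F}$ on $\theta^\perp$. By Proposition \ref{varent}, this is at most zero.
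\end{proof}

\begin{lem}\label{moments}
Suppose $q>0$ and $\E|\theta\cdot Y|^q=\E|\zeta|^q$. Let $\psi$ be continuous and strictly convex on $[0,\infty)$, with polynomial growth. If $p\ge2$, then
\[\E\,\psi(|\theta\cdot Y|^q)\ge\E\,\psi(|\zeta|^q).\]
If $1\le p\le2$, the inequality is reversed. In both cases, equality holds only if $\theta\cdot Y$ has the law of $\zeta$.
\end{lem}

\begin{proof}
Let $p\ge2$, and let $\rho(t)$, $t>0$, be the density of $\theta\cdot Y$ divided by that of $\zeta$. For every affine function $l$ we have
\begin{equation}\label{orth}
\E\big[(\rho(|\zeta|)-1)\,l(|\zeta|^q)\big]=0.
\end{equation}
Suppose $\rho\not\equiv1$. By Theorem \ref{main3}, $\log\rho$ is a convex function of $t^p$. Hence $\{\rho<1\}$ is a nonempty interval $(t_1,t_2)$.

If $t_1=0$ or $t_2=\infty$, we could choose $l$ with $l(t^q)$ negative on this interval and nonnegative elsewhere, contradicting (\ref{orth}). So we may let $l$ be the affine function that agrees with $\psi$ at $t_1^q$ and $t_2^q$. Then $(\rho(t)-1)(\psi-l)(t^q)$ is nonnegative everywhere and positive on $(t_1,t_2)$. With (\ref{orth}), this gives the strict inequality. For $p\le2$, argue in the same way with $\{\rho>1\}$.
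\end{proof}

\begin{lem}\label{split}
Suppose $1<p<\infty$, $p\ne2$, and $\theta\cdot Y$ has the law of $\zeta$. Then there is a vector $v$ such that
\[\theta\cdot v=1,\qquad N_{p,\mu}(v)=1,\qquad\supp\mu\subseteq\R\theta\cup v^\perp.\]
\end{lem}

\begin{proof}
Let $v$ minimize $N=N_{p,\mu}$ subject to $\theta\cdot v=1$. By (\ref{gform}), $-s^{-1}\log g(s^{1/p})\to N(v)$ as $s\to\infty$. Since $g(t)=g(0)e^{-|t|^p}$, we get $N(v)=1$ and, for all $t>0$,
\begin{equation}\label{const}
\int_{\theta^\perp}e^{-D_t(x)}\,dx=\int_{\theta^\perp}e^{-N(x)}\,dx,\qquad D_t(x)=N(tv+x)-N(tv).
\end{equation}
As $\nabla N(v)$ is orthogonal to $\theta^\perp$, we have $D_t(x)=\int\delta(t\,b\cdot v,\,b\cdot x)\,d\mu(b)$, where
\[\delta(\alpha,\beta)=|\alpha+\beta|^p-|\alpha|^p-p\operatorname{sgn}(\alpha)|\alpha|^{p-1}\beta.\]
For $\beta\ne0$ we have $\delta(\alpha,\beta)=|\beta|^p\delta(\alpha/\beta,1)$. The function $\delta(r,1)$ is positive and continuous, and it is asymptotic to $\frac12p(p-1)|r|^{p-2}$ as $|r|\to\infty$.

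Let $E$ be the subspace of all $x\in\theta^\perp$ such that $b\cdot x=0$ for $\mu$-almost every $b\notin v^\perp$. It remains to show that $E=\theta^\perp$.

If $p>2$, then $D_t\ge cN$ for some $c>0$. By Fatou's lemma, $D_t(x)\to\infty$ as $t\to\infty$ for $x\notin E$. If $E\ne\theta^\perp$, the left side of (\ref{const}) would tend to zero, which is impossible.

If $p<2$, dominated convergence gives $D_t(x)\to N_0(x)=\int_{v^\perp}|b\cdot x|^p\,d\mu(b)$. By (\ref{const}) and Fatou's lemma, $\int_{\theta^\perp}e^{-N_0}\le\int_{\theta^\perp}e^{-N}$. Since $N_0\le N$, it follows that $N_0=N$ on $\theta^\perp$, that is, $E=\theta^\perp$.
\end{proof}

\section{Monotonicity in the exponent}

For a compact set $A$ that spans $\R^n$, let $\mathcal M(A)$ be the set of Borel measures on $A$ of total mass $n$, and put
\[\Phi_p(A)=\inf\{I_p(\mu):\mu\in\mathcal M(A)\}.\]
Meyer and Pajor \cite{MP} proved that the normalized volume of the section of $B_p^m$ by a fixed subspace is monotone in $p$. In the next result the measure is optimized for each $p$, and the direction of monotonicity changes at $p=2$.

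\begin{theorem}\label{mono}
The function $p\mapsto\Phi_p(A)$ is nondecreasing on $[1,2]$ and nonincreasing on $[2,\infty)$. If it is constant on an interval of positive length, then its value there is $2^n/|\det(b_1,\dots,b_n)|$ for some linearly independent $b_1,\dots,b_n\in A$.
\end{theorem}

\begin{proof}
The set $\mathcal M(A)$ is weakly compact, and $(p,\mu)\mapsto I_p(\mu)$ is lower semicontinuous by Fatou's lemma. Hence the infimum is attained, necessarily at a spanning measure, and $\Phi_p(A)$ is lower semicontinuous in $p$. For spanning $\mu\in\mathcal M(A)$, the bound $N_{p,\mu}\ge N_{1,\mu}-n$ allows us to differentiate $I_p(\mu)$ in $p$ under the integral sign. In particular, $\Phi_p(A)$ is an infimum of continuous functions of $p$. So it is also upper semicontinuous, and hence continuous.

Fix $p>1$ and a minimizer $\mu$. For $b\in A$, the right derivative of $I_p((1-\varepsilon)\mu+\varepsilon n\delta_b)$ at $\varepsilon=0$ is nonnegative. By (\ref{energy}), this means that $\E|b\cdot Y|^p\le1/p$. Integrating with respect to $\mu$ and using (\ref{energy}) again, we find
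\begin{equation}\label{opt}
\E|b\cdot Y|^p=\frac1p=\E|\zeta|^p\qquad\text{for all }b\in\supp\mu.
\end{equation}

Let $\psi(s)=s\log s$. Since $2\Gamma(1+1/p)=\int_\R e^{-|t|^p}dt$ and $\mu$ has mass $n$,
\begin{equation}\label{deriv}
\frac{d}{dr}\Big|_{r=p}\log I_r(\mu)=\frac1p\int\Big(\E\,\psi(|\zeta|^p)-\E\,\psi(|b\cdot Y|^p)\Big)\,d\mu(b).
\end{equation}
By (\ref{opt}) and Lemma \ref{moments}, this is nonpositive if $p>2$ and nonnegative if $p<2$. Now $\Phi_r(A)\le I_r(\mu)$ for all $r$, with equality at $r=p$. Therefore
\[\limsup_{\varepsilon\to0^+}\frac{\Phi_{p\pm\varepsilon}(A)-\Phi_p(A)}\varepsilon\le0,\]
with the upper sign for every $p>2$ and the lower sign for every $1<p<2$. For a continuous function, these inequalities imply the asserted monotonicity.

Finally, suppose that $\Phi_r(A)$ is constant for $r$ near some $p>1$, $p\ne2$, and let $\mu$ be a minimizer for $p$. Then $r\mapsto I_r(\mu)$ has a local minimum at $p$, so (\ref{deriv}) vanishes. The integrand in (\ref{deriv}) is continuous and of one sign on $\supp\mu$. Hence, by Lemma \ref{moments}, $\theta\cdot Y$ has the law of $\zeta$ for every $\theta\in\supp\mu$.

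Fix such a $\theta$ and let $v$ be given by Lemma \ref{split}. By (\ref{opt}), the only multiples of $\theta$ that can lie in $\supp\mu$ are $\pm\theta$. Thus
\[1=N_{p,\mu}(v)=\mu(\{\theta,-\theta\}).\]
Since $\mu$ is spanning and has mass $n$, it follows that $N_{p,\mu}(x)=\sum_{i=1}^n|b_i\cdot x|^p$ for a basis $b_1,\dots,b_n\in A$. Consequently $I_p(\mu)=2^n/|\det(b_1,\dots,b_n)|$.
\end{proof}

\section{Proof of the main results}

Theorem \ref{main1} is the case $\mu=\mu_K$ of a more general statement.

\begin{theorem}\label{general}
Suppose $1\le p<\infty$, $K$ is an origin-symmetric convex body in $\R^n$, and $\mu$ is a Borel measure of total mass $n$ on $K^*$. Then
\[\int_{\R^n}\exp\Big(-\int|b\cdot x|^p\,d\mu(b)\Big)\,dx\ge\Gamma(1+1/p)^n\,V(K).\]
If $p>1$ and equality holds, then $K$ is a parallelotope.
\end{theorem}

\begin{proof}
We have to show that $\Phi_p(K^*)\ge V(K)$.

Let $p\ge2$ and $0<\lambda<1$. For every $q$ and every $\mu\in\mathcal M(K^*)$, we have $N_{q,\mu}\le n\lambda^q$ on $\lambda K$. Hence, by Theorem \ref{mono}, for $q\ge p$,
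\[\Phi_p(K^*)\ge\Phi_q(K^*)\ge\Gamma(1+1/q)^{-n}e^{-n\lambda^q}\lambda^n\,V(K).\]
Now let $q\to\infty$ and then $\lambda\to1$.

For $1\le p\le2$, Theorem \ref{mono} reduces the claim to $p=1$. Let $\mu\in\mathcal M(K^*)$ be spanning. Consider the even part of the image of $|b|\,d\mu(b)$ under $b\mapsto b/|b|$, and write it as $S(L,\cdot)/V(L)$ with $L$ origin-symmetric. Then $\{N_{1,\mu}\le1\}=\Pi_1^*L$, and
\[\frac1{nV(L)}\int_{S^{n-1}}h(K,u)\,dS(L,u)=\frac1n\int h(K,b)\,d\mu(b)\le1.\]
By (\ref{polar}), Proposition \ref{LH} and (\ref{mink}), we get $I_1(\mu)\ge V(L)\ge V(K)$.

Suppose that equality holds for some $p>1$. Then, by monotonicity, $\Phi_q(K^*)=V(K)$ for all $q\in[1,p]$ or for all $q\in[p,\infty)$. By Theorem \ref{mono}, there is a basis $b_1,\dots,b_n\in K^*$ such that the parallelotope $\{x:|b_i\cdot x|\le1\text{ for all }i\}$ has volume $V(K)$. It contains $K$, so it equals $K$.
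\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Apply Theorem \ref{general} to $\mu_K$, and use (\ref{polar}) and (\ref{muK}). Equality holds for parallelotopes because $\Pi_p^*[-1,1]^n=B_p^n$ and $\Pi_p^*$ commutes with invertible linear maps.
\end{proof}

For Theorem \ref{main2} we apply the same principle in $\R^{n+1}$. Here the endpoint $p=1$ follows from the Brunn--Minkowski inequality.

\begin{proof}[Proof of Theorem \ref{main2}]
Put $m=n+1$ and $A=(-K^*)\times\{1\}\subseteq\R^m$. The cone over $K$ is
\[C=\{(rx,r):x\in K,\ r\ge0\}=\{z\in\R^m:a\cdot z\ge0\text{ for all }a\in A\}.\]
Let $\hat\mu$ be the image of $\frac mn\mu_K$ under $b\mapsto(-b,1)$. Then $\hat\mu\in\mathcal M(A)$ and $\widehat\Pi_p^*K=\{N_{p,\hat\mu}\le1\}$. By (\ref{polar}), the desired inequality reads
\[I_p(\hat\mu)\ge2^m\gamma,\qquad\text{where }\gamma=\frac{n!\,V(K)}{m^m}.\]
By Theorem \ref{mono}, it suffices to show that $I_1(\mu)\ge2^m\gamma$ for every spanning $\mu\in\mathcal M(A)$. We may assume that $\mu=\sum_jc_j\delta_{a_j}$ has finite support.

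Write $\sum_jc_ja_j=m(-w,1)$. On $C$ the function $N_{1,\mu}$ is linear. Since the centroid of $K$ is the origin, Jensen's inequality gives, as in \cite{SW},
\begin{equation}\label{jensen}
\int_Ce^{-N_{1,\mu}(z)}\,dz=\int_0^\infty r^ne^{-mr}\int_Ke^{mr\,w\cdot x}\,dx\,dr\ge\gamma.
\end{equation}
Let $\eta_j$ be independent standard exponential variables, and consider the random polytope
\[Q=\{z\in\R^m:c_j|a_j\cdot z|\le\eta_j\text{ for all }j\}.\]
A point $z$ lies in $Q$ with probability $e^{-N_{1,\mu}(z)}$. On $Q\cap C$ we have $0\le c_j\,a_j\cdot z\le\eta_j$, so $(Q\cap C)-(Q\cap C)\subseteq Q$. By the Brunn--Minkowski inequality, $V(Q)\ge2^mV(Q\cap C)$. Taking expectations and using (\ref{jensen}), we obtain
\[I_1(\mu)\ge2^m\int_Ce^{-N_{1,\mu}(z)}\,dz\ge2^m\gamma.\]

Suppose $K$ is a simplex with centroid at the origin. Then $\hat\mu$ consists of unit masses at the inner facet normals $a_1,\dots,a_m\in A$ of $C$, and $w=o$ by (\ref{muK}). So (\ref{jensen}) is an equality, which says that $\gamma=1/|\det(a_1,\dots,a_m)|$. Hence $I_p(\hat\mu)=2^m\gamma$.

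Conversely, suppose that equality holds for some $p>1$. Then $\Phi_q(A)=2^m\gamma$ for $q\in[1,p]$. By Theorem \ref{mono}, $\gamma=1/|\det(a_1,\dots,a_m)|$ for a basis $a_1,\dots,a_m\in A$. The simplicial cone $C'=\{z:a_i\cdot z\ge0\text{ for all }i\}$ contains $C$. Applying (\ref{jensen}) to $\sum_i\delta_{a_i}$, we get
\[\int_{C'}e^{-\sum_ia_i\cdot z}\,dz=\gamma\le\int_Ce^{-\sum_ia_i\cdot z}\,dz.\]
Therefore $C=C'$, and $K$ is a simplex.
\end{proof}

\section{Applications}

We first record consequences for symmetric bodies and then turn to the asymmetric problem.

For a measure $\nu$ and a positive continuous function $f$ on $S^{n-1}$, the Wulff shape is
\[W_{\nu,f}=\{x:x\cdot u\le f(u)\text{ for all }u\in\supp\nu\}.\]
The polar $L_p$ zonoid of $\nu$ is $Z_p^*\nu=\{N_{p,\nu}\le1\}$.

\begin{corol}
Suppose $1\le p<\infty$, $\nu$ is an even spanning measure on $S^{n-1}$, and $f$ is even, positive and continuous. Then
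\[V(W_{\nu,f})\le\left(\frac2{n^{1/p}}\right)^n\|f\|_{L^p(\nu)}^n\,\frac{V(Z_p^*\nu)}{V(B_p^n)}.\]
\end{corol}

\begin{proof}
By scaling $f$, we may assume that $\int f^p\,d\nu=n$. Apply Theorem \ref{general} to $K=W_{\nu,f}$ and the image of $f^p\,d\nu$ under $u\mapsto u/f(u)$, and use (\ref{polar}).
\end{proof}

For $p=2$ and isotropic $\nu$, this is the inequality for symmetric Wulff shapes of \cite{LYZ04} (see \cite[Theorem 3.1]{SW}), which contains Ball's volume ratio inequality for symmetric bodies. For isotropic $\nu$ it is known that $V(W_{\nu,1})/2^n$ and $V(Z_p^*\nu)/V(B_p^n)$ are both at most one \cite{ball91,LYZ04}. The corollary shows that the first ratio never exceeds the second.

Next, we obtain a sharp volumetric bound for the $p$-summing norm $\pi_p$.

\begin{corol}
Suppose $1\le p<\infty$, and let $E$ and $F$ be normed spaces on $\R^n$ with unit balls $B_E$ and $B_F$. Then
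\[\pi_p(\mathrm{id}:E\to F)\ge\frac{n^{1/p}}2\left(\frac{V(B_p^n)\,V(B_E)}{V(B_F)}\right)^{1/n},\]
with equality for $E=\ell_\infty^n$ and $F=\ell_p^n$.
\end{corol}

\begin{proof}
Write $\pi$ for the left side. By Pietsch's domination theorem \cite{DJT}, $\pi$ is the least constant for which some $\mu\in\mathcal M(B_E^*)$ satisfies $n\|x\|_F^p\le\pi^pN_{p,\mu}(x)$ for all $x$. Thus $B_F\supseteq n^{1/p}\pi^{-1}\{N_{p,\mu}\le1\}$, and Theorem \ref{general} applies. In the equality case, take $\mu=\sum_i\delta_{e_i}$.
\end{proof}

Theorem \ref{main3} also identifies the coordinate directions of $B_p^n$ as extremal for the comparison of moments.

\begin{corol}
Let $X$ be uniformly distributed on the unit ball of an $n$-dimensional subspace of $L_p$, and let $X'$ be uniformly distributed on $B_p^n$. If $1\le p\le2$, $0<q<r$ and $\theta\ne o$, then
\[\frac{(\E|\theta\cdot X|^r)^{1/r}}{(\E|\theta\cdot X|^q)^{1/q}}\le\frac{(\E|e_1\cdot X'|^r)^{1/r}}{(\E|e_1\cdot X'|^q)^{1/q}}.\]
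For $p\ge2$ the inequality is reversed.
\end{corol}

\begin{proof}
By polar coordinates, $\E|\theta\cdot Y|^s/\E|\theta\cdot X|^s$ depends only on $n$, $p$ and $s$. Rescale $\theta$ and apply Lemma \ref{moments} with $\psi(s)=s^{r/q}$.
\end{proof}

For asymmetric bodies and $1\le p\le2$, Theorem \ref{main2} determines the minimal volume radius of $\Pi_p^*K$ up to a factor that tends to one as $n\to\infty$.

\begin{corol}
Suppose $1\le p\le2$. If a convex body $K$ and a simplex $T$ in $\R^n$ have their centroids at the origin, then
\[\frac{V(\Pi_p^*K)}{V(K)}\ge\frac1{n+1}\,\frac{V(\Pi_p^*T)}{V(T)}.\]
\end{corol}

\begin{proof}
Put $r_0=(n+1)^{-1/p}$. The origin-symmetric body $\widehat\Pi_p^*K$ contains the points $(o,\pm r_0)$. By (\ref{muK}) and Jensen's inequality, it lies in the slab $|r|\le r_0$. It contains the double cone over its section by $r=0$, and by Brunn's theorem no parallel section is larger. Hence
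\[\frac c{n+1}\,V(\Pi_p^*K)\le V(\widehat\Pi_p^*K)\le c\,V(\Pi_p^*K),\qquad c=2r_0\Big(\frac n{n+1}\Big)^{n/p}.\]
Use the upper bound for $K$, the lower bound for $T$, and Theorem \ref{main2}.
\end{proof}

For $p>2$ our result for asymmetric bodies is weaker. Since $K^*\subseteq(K\cap-K)^*$, Theorem \ref{general} gives, for every convex body $K$,
\begin{equation}\label{KcapK}
V(\Pi_p^*K)\ge2^{-n}V(B_p^n)\,V(K\cap-K).
\end{equation}
As $p\to\infty$, the body $\Pi_p^*K$ tends to $K\cap-K$. The maximum of $V(K\cap-K)/V(K)$ over the translates of $K$ is the Kovner--Besicovitch measure of symmetry. F\'ary and R\'edei \cite{FR} conjectured that it is smallest for simplices, where it is of order $(2/e)^n$. The classical lower bound $2^{-n}$ was improved in \cite{HSTV,CHMT}. Combined with the slicing theorem \cite{KL}, the latter paper gives $2^{-n}e^{cn}$ for a small absolute constant $c>0$.

We close with an explicit bound, independent of the preceding sections. We know of no reference for it, although the proof is so short that it may have been noticed before.

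\begin{prop}
Every convex body in $\R^n$ has a translate $K$ with
\[V(K\cap-K)\ge\Big(\frac{16}{27}\Big)^nV(K).\]
For this translate, $V(\Pi_p^*K)\ge(8/27)^n\,V(B_p^n)\,V(K)$ for every $p\ge1$.
\end{prop}

\begin{proof}
Assume that $V(K)=1$, and let
\[f(x)=V(K\cap(x-K)),\qquad g(x)=V(K\cap(x+K)).\]
Both functions have integral one. Their Fourier transforms have the same modulus, so $\int f^2=\int g^2$. By the Brunn--Minkowski inequality, $g^{1/n}$ is concave on $K-K$. Since $g(o)=1$, for $x\in K-K$ we have
\[g\big(\tfrac23x\big)^{2/n}\ge\Big(\tfrac13+\tfrac23\,g(x)^{1/n}\Big)^2\ge\tfrac89\,g(x)^{1/n}.\]
Therefore
\[\max f\ge\int f^2=\int g^2=\Big(\frac23\Big)^n\int g\big(\tfrac23x\big)^2\,dx\ge\Big(\frac{16}{27}\Big)^n.\]
If the maximum is attained at $2z$, then $K-z$ is the required translate. The second claim follows from (\ref{KcapK}).
\end{proof}

As in \cite{HSTV}, this bears on Hadwiger's covering problem. By the Rogers--Zong bound \cite{RZ}, $K$ can be covered by $O(n\log n)\,V(K-L)/V(L)$ translates of a convex body $L$. Take for $L$ a slightly smaller dilate of $K\cap-K$, so that $K-L\subseteq2K$. It follows that every convex body in $\R^n$ can be covered by $O(n\log n)\,(27/8)^n$ translates of its interior.

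\end{document}
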